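\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\def\bC{\mathbb{C}} \def\bK{\mathbb{K}} \def\bP{\mathbb{P}} \def\bR{\mathbb{R}}
\def\cD{\mathcal{D}} \def\cE{\mathcal{E}} \def\cG{\mathcal{G}} \def\cL{\mathcal{L}}
\def\cM{\mathcal{M}} \def\cN{\mathcal{N}} \def\cO{\mathcal{O}} \def\cT{\mathcal{T}}
\def\cU{\mathcal{U}} \def\cX{\mathcal{X}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\HH}{H}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[A second main theorem for almost every fibre]{A truncated second main theorem for almost every fibre of a family of projective varieties}
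\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a second main theorem with truncation at level one for almost every fibre of an arbitrary family of projective log pairs, in any dimension and for all entire curves not contained in the boundary. The proof shows that the positive part of the conormal bundle of an entire curve comes from an algebraic foliation, and deduces a generic smoothness theorem for entire curves.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Families of pairs}
A \emph{pair} $(X,D)$ consists of a connected smooth complex projective variety $X$ and a simple normal crossing divisor $D$, possibly empty. An \emph{entire curve in} $(X,D)$ is a non-constant holomorphic map $f\colon\bC\to X$ with $f(\bC)\not\subset D$.

\begin{defn}
A family of pairs $(\cX,\cD)\to S$ is a smooth projective morphism $\cX\to S$ with connected fibres onto a smooth complex variety, together with a relative simple normal crossing divisor $\cD$. An $\bR$-divisor $L$ on a fibre $X_s$ controls the family at $s$ if both $L$ and the twisted bundle $T_\cX(-\log\cD)_{|X_s}\langle L\rangle$ are nef.
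\end{defn}

Any sufficiently ample $L$ controls the family. The condition involves the total space, so $L$ can often be taken very small compared with $K_{X_s}+D_s$. For instance, the hyperplane class controls the family of all normal crossing arrangements in $\bP^n$ with components of given degrees.

\subsection{The Griffiths--Vojta conjecture}
The quantitative form of the Green--Griffiths--Lang conjecture predicts that a Zariski dense entire curve in $(X,D)$ satisfies
\begin{equation}\label{GV}
T(r,f,K_X+D)\le N^{(1)}(r,f,D)+o(T(r))\;||.
\end{equation}
Here $T(r)$ is the characteristic function of $f$ for an ample line bundle, $N^{(1)}$ counts each point of $f^{-1}(D)$ once, and $||$ indicates that a set of radii of finite logarithmic measure is omitted.

For abelian varieties, \eqref{GV} is due to Yamanoi \cite{Yam}. A version in families, for orbits of one-parameter subgroups, is the main ingredient in Brunebarbe's proof of the relative Green--Griffiths--Lang conjecture for varieties of maximal Albanese dimension \cite{Bru}. Both arguments depend on the group law. The estimate below holds in any family.

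\subsection{Main results}

\begin{thmintro}\label{A}
Let $(\cX,\cD)\to S$ be a family of pairs of relative dimension $n$. There is a set $\Sigma\subset S$ of Lebesgue measure zero with the following property. If $s\notin\Sigma$ and $L$ controls the family at $s$, then every entire curve $f$ in $(X_s,D_s)$ satisfies
\[T(r,f,K_{X_s}+D_s)\le N^{(1)}(r,f,D_s)+(n-1)\,T(r,f,L)+o(T(r))\;||.\]
\end{thmintro}

Nothing is assumed about the growth of $f$ or its Zariski closure. When $\cD=\varnothing$, Brody's theorem shows that $X_s$ is Kobayashi hyperbolic as soon as $s\notin\Sigma$ and $K_{X_s}-(n-1)L$ is ample.

\begin{thmintro}\label{B}
Let $X$ be a smooth subvariety of dimension $n$ of a projective space, let $H$ be its hyperplane class, and let $t\ge1$ be such that $T_X\langle tH\rangle$ is nef. For almost every choice of hypersurface sections $D_1,\dots,D_q$ of prescribed degrees, every entire curve in $(X,D=\sum D_i)$ satisfies
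\[T(r,f,K_X+D)\le N^{(1)}(r,f,D)+(n-1)t\,T(r,f,H)+o(T(r))\;||.\]
In particular, for almost every union $D$ of $q$ hyperplanes of $\bP^n$,
\begin{equation}\label{Cartan}
(q-2n)\,T(r,f,H)\le N^{(1)}(r,f,D)+o(T(r))\;||.
\end{equation}
\end{thmintro}

Cartan's theorem \cite{Car} truncates at level $n$, and does so separately for each hyperplane. In \eqref{Cartan} a point counts once, whatever the orders of contact and the number of hyperplanes through it. For $q>2n$ the coefficient $q-2n$ is optimal. Hence so is the coefficient $n-1$ in Theorem \ref{A}.

On abelian varieties we obtain an estimate which, unlike those of \cite{Yam,Bru}, has a smaller coefficient but no exceptional subvariety.

\begin{thmintro}\label{C}
Let $\Theta$ be an ample divisor on an abelian variety $A$ of dimension $n$, and let $m>n$. For almost every $D\in|m\Theta|$, every entire curve in $(A,D)$ satisfies
\[\tfrac{m-n}{m-1}\,T(r,f,D)\le N^{(1)}(r,f,D)+o(T(r))\;||.\]
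\end{thmintro}

The first half of the proof of Theorem \ref{A} is a structure theorem that holds for every pair. Let $\bK$ be the field generated by the coordinates of $f$ and their derivatives. Let $N_f^*$ be the space of logarithmic $1$-forms along $f$, with coefficients in $\bK$, that vanish on $f'$. Its subspaces have slopes in the sense of Nevanlinna theory, once a sequence of radii has been chosen (section \ref{prelim}).

\begin{thmintro}\label{D}
Let $f$ be an entire curve in a pair $(X,D)$. There exist a smooth affine variety $Y$ with $\bC(Y)\subset\bK$, a morphism $\varpi\colon Y\to X\setminus D$ and a non-singular algebraic foliation $\cG$ on $Y$ such that:
\begin{enumerate}
\item the induced meromorphic map $f_Y\colon\bC\dashrightarrow Y$ lifts $f$ and is tangent to $\cG$;
\item every subspace of $N_f^*$ of positive minimal slope annihilates $d\varpi(T_\cG)$.
\end{enumerate}
\end{thmintro}

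For the second half, we approximate the leaf containing $f$ by algebraic varieties whose degree is polynomial in $T(r)$. By Theorem \ref{D} these depend on a fixed number of parameters. A quantitative form of generic smoothness then applies to them, at a cost that is only logarithmic in the degree.

We do not prove \eqref{GV} itself. The term $(n-1)T(r,f,L)$ is necessary when all curves are allowed, and our method does not remove it for Zariski dense ones. Nor do we show that $\Sigma$ lies in a countable union of proper subvarieties.

\subsection{Earlier results}
For algebraic curves in a very general fibre, the inequality of Theorem \ref{A}, with a genus term, comes from the variational method of Clemens, Ein and Voisin \cite{Cle,Ein,Voi}. Its logarithmic form is in \cite{Che,PR}. That method uses the countability of the components of the Hilbert scheme, which has no counterpart for entire curves. Siu's slanted vector fields are a substitute in high degree. They lead to the level one estimate of Huynh, Vu and Xie for general hypersurfaces \cite{HVX}.

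Guo, Hou and Xie recently proved the Green--Griffiths--Lang conjecture and \eqref{GV} for surfaces \cite{GHXa,GHXb}. They also proved the hyperbolicity of the complement of almost every hypersurface of degree at least $2n+1$ in $\bP^n$. In \cite[\S1]{GHXb} they note that their method gives no second main theorem, and they leave this open for $n\ge3$. Theorem \ref{A} treats that question for arbitrary families.

Several ideas are borrowed. The degrees of section \ref{prelim} are those of globally valued fields \cite{BDHS}. The count of jet differentials in Proposition \ref{degree} goes back to Demailly \cite{Dem}. An inequality of the same kind is used for surfaces in \cite[\S2]{GHXb}, where the concentration of row degrees is also traced to Cadorel and to OpenAI. Proposition \ref{algebraicity} adapts the algebraicity arguments of Bost and of Bogomolov--McQuillan \cite{Bos,BM}. Section \ref{smoothness} combines the auxiliary polynomials of transcendence theory with a quantitative version, in the manner of Yomdin \cite{Yom}, of Teissier's condition (c) \cite{Tei}.

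\subsection{Conventions}
We use the notation and basic results of Nevanlinna theory as in \cite{NW}. Vector bundles on projective varieties carry smooth Hermitian metrics. The letters $c$ and $C$ denote positive constants, which may depend on $f$ but never on the radius.

\section{Preliminaries}\label{prelim}

\subsection{Degrees}
Fix an entire curve $f$ in a pair $(X,D)$ of dimension $n$. Call a radius $r$ \emph{regular} if $T(r(1+3/T(r)))\le2T(r)$. By Borel's lemma the other radii have finite logarithmic measure. We fix a sequence of regular radii tending to infinity, take all limits along a non-principal ultrafilter on it, and write $T=T(r)$.

Let $\bK$ be the differential field of meromorphic functions generated over $\bC$ by the pull-backs of the rational functions on the Zariski closure of $f(\bC)$. It is finitely generated as a differential field, of differential transcendence degree at most $n$. The lemma on the logarithmic derivative gives, for $g\in\bK^\times$,
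\begin{equation}\label{LDL}
T(r(1+2/T),g)=O(T),\qquad m(r,g'/g)=O(\log T).
\end{equation}
We write $\Phi\prec1$ if the function $\Phi$ is bounded by a constant times a finite product of terms $\max(1,|g'/g|)$ with $g\in\bK^\times$. In that case $m(r,\Phi)=O(\log T)$. Note that $|g^{(j)}|\prec1$ on any set where $g$ is bounded.

A \emph{model} is a smooth projective variety $Y$ with an inclusion $\bC(Y)\subset\bK$. It carries a Zariski dense curve $f_Y\colon\bC\to Y$. For a line bundle $M$ on $Y$ we put
\[\deg M=\lim T(r,f_Y,M)/T.\]
This is compatible with pull-back, depends only on the numerical class, and is non-negative on effective divisors. So it is given by a movable curve class on $Y$.

\subsection{Lattices}
A \emph{lattice} $U$ is a finite-dimensional $\bK$-vector space $U_\bK$, together with a vector bundle on a model whose generic fibre, extended to $\bK$, is identified with $U_\bK$. We identify a bundle with its pull-backs to higher models.

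Any subspace of $U_\bK$ becomes a subbundle on a suitable model. So subspaces and quotients have induced lattices. Images, sums and intersections of lattices are defined in the same way, and a finite set of vectors $v_i$ spans a lattice $\sum\cO v_i$.

A lattice gives a holomorphic bundle on $\bC$, with a norm defined up to a bounded factor. It has a degree $\deg\det U$ and a slope $\mu(U)=\deg U/\rk U$. Let $\mu_{\max}(U)$ be the supremum of the slopes of its non-zero subspaces, and $\mu_{\min}(U)$ the infimum of the slopes of its non-zero quotients. Both are finite.

Let $\phi\colon U_\bK\to V_\bK$ be linear. On a suitable model, $\log^+\|\phi\|$ is a Weil function for the polar divisor of $\phi$. The degree of this divisor is the \emph{defect} of $\phi$. By the first main theorem it equals
\[\delta(\phi)=\lim\big(N(r,\text{poles of }\phi)+m(r,\|\phi\|)\big)/T.\]

\begin{lem}\label{slopes}
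\begin{enumerate}
\item If $\phi\ne0$, then $\mu_{\min}(U)\le\mu_{\max}(V)+\delta(\phi)$. If $\phi$ is injective, then $\mu_{\max}(U)\le\mu_{\max}(V)+\delta(\phi)$. If it is bijective, then $\mu(U)\le\mu(V)+\delta(\phi)$.
\item The condition $\mu_{\min}>\lambda$ is preserved by quotients, extensions and sums, and by enlarging the lattice in a given space.
\item $\mu_{\max}(U\otimes V)\le\mu_{\max}(U)+\mu_{\max}(V)$.
\item If $\mu(U)>\lambda$, then $U$ has a non-zero subspace with $\mu_{\min}>\lambda$.
\end{enumerate}
\end{lem}
\begin{proof}
The first two items are formal.

A subspace of $U\otimes V$ is a subbundle on some model. There the tensor product theorem for movable classes \cite[Theorem 4.2]{GKP} bounds its slope by the sum of the maximal slopes of subsheaves of $U$ and $V$. Saturating a subsheaf on a higher model does not decrease its degree. This gives (3).

For (4), take $\lambda<\lambda'<\mu(U)$, and a subspace of least dimension on which $\deg-\lambda'\rk$ is at least as large as on $U$. All its non-zero quotients have slope $>\lambda'$.
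\end{proof}

The \emph{conormal lattice} $N_f^*$ is the kernel of the contraction with $f'$ on $f^*\Omega_X(\log D)$. It has rank $n-1$. The contraction has norm $\prec1$, and its only poles are simple poles on $f^{-1}(D)$. Therefore
\begin{equation}\label{conormal}
\deg N_f^*\ge\deg(K_X+D)-\lim N^{(1)}(r,f,D)/T.
\end{equation}

\subsection{Semialgebraic functions}
We use the Remez inequality in the following form. On an interval or a circle, a polynomial $Q$ of degree $d$ satisfies $|Q|\ge(c\kappa)^d\max|Q|$ outside a subset of proportion $\kappa$. Applied one variable at a time, it gives a similar bound on a torus.

The \emph{complexity} of a semialgebraic set or map is a bound for the number and the degrees of the polynomials that define it. When the number of variables is fixed, quantifier elimination and the choice of a semialgebraic section of a projection increase the complexity at most polynomially. The number of connected components is also polynomially bounded. These facts follow from cylindrical decomposition \cite[Chapters 5 and 11]{BPR}, and the bounds do not depend on the coefficients.

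\begin{lem}\label{algLDL}
Let $g$ be a complex-valued semialgebraic function of complexity at most $d\ge2$ on a subset of $[0,1]$. For $\Lambda>0$, the set where $|g'|>\Lambda|g|$ has measure at most $d^{O(1)}/\Lambda$.
\end{lem}
\begin{proof}
We may assume that $g$ is real. Up to finitely many points, the set is a union of $d^{O(1)}$ intervals $J$ with two properties. On $J$, the function $\log|g|$ is monotone with speed $>\Lambda$, and $g$ satisfies a non-trivial relation $\sum_ip_i(t)g^i=0$ of degree at most $d$.

On half of $J$, every $p_i$ satisfies $|p_i|\ge(c/d)^d\max_J|p_i|$. The two largest terms of the relation differ by a factor of at most $d$. Hence on that half $\log|g|$ lies within $O(d\log d)$ of one of $(d+1)^2$ constants. It follows that $\Lambda|J|=O(d^4)$.
\end{proof}

\section{Generalities on differential forms along an entire curve}

Put $\Omega=\Omega_{\bK/\bC}$. The rule $(a\,dg)'=a'dg+a\,dg'$ makes it a finitely generated module over the Noetherian ring $\bK[d/dz]$. Let $\iota\colon\Omega\to\bK$ be the contraction, $\iota(a\,dg)=ag'$. For a subfield $F\subset\bK$, let $\bK\,dF\subset\Omega$ be the span of the differentials of its elements.

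\begin{defn}
For a finite set $G\subset\bK^\times$, put
\[\Lambda_G=\Big(\sum_{g\in G}\cO\dlog g\Big)\cap\iota^{-1}(\cO).\]
A lattice in a subspace of $\Omega$ is admissible if it is contained in some $\Lambda_G$.
\end{defn}

Sums of admissible lattices are admissible. On a model $Y$, the map $\iota\colon\Omega_Y\to\cO$ has defect zero. So $\Omega_Y$ becomes admissible after a twist by a line bundle of degree zero.

\begin{lem}\label{descent}
Let $F\subset\bK$ be finitely generated over $\bC$. An admissible lattice $U$ with $U_\bK\subset\bK\,dF$ is contained in $\Lambda_G$ for some $G\subset F^\times$.
\end{lem}
\begin{proof}
Suppose that $U\subset\Lambda_{G_0}$. By weak toroidalization \cite[Theorem 1.1]{ADK}, the extension $F\subset F(G_0)$ is induced by a toroidal morphism of pairs $(Y',B')\to(Y,B)$ such that $B'$ contains the divisors of the elements of $G_0$. Then $U\subset\Omega_{Y'}(\log B')$. The pull-back of $\Omega_Y(\log B)$ is a subbundle of $\Omega_{Y'}(\log B')$, so $U\subset\Omega_Y(\log B)$. The latter is locally generated by forms $\dlog g$, with $g$ in a finite subset of $F^\times$.
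\end{proof}

\begin{lem}\label{calculus}
Let $U\subset\Lambda_G$ be a non-zero lattice and let $\epsilon>0$.
\begin{enumerate}
\item The space $U_\bK+U_\bK'$ has an admissible lattice with $\mu_{\min}>\mu_{\min}(U)-\epsilon$.
\item For some $G_1\supset G$, the linear map $U\to\bigwedge^2(\Lambda_{G_1}/U)$ induced by $d$ has defect $<\epsilon$. Here $\Lambda_{G_1}/U$ is the lattice induced on the quotient by $U_\bK$.
\item Suppose that $G\subset F$ with $F$ finitely generated, and let $F^+$ be generated by $F$ and its first derivatives. There is a model $Y$ with $\bC(Y)=F^+$ such that the linear map
\[U_\bK\to\bK\,dF^+/\bK\,dF,\qquad\alpha\mapsto\alpha',\]
has defect $<\epsilon$, the target carrying the image of $\Omega_Y$.
\end{enumerate}
\end{lem}
\begin{proof}
Cover a model by finitely many compact subsets of Zariski open sets that trivialize $U$. This gives finitely many bases of $U_\bK$ such that, at each $z\in\bC$, one of them is a local frame, uniformly comparable to an orthonormal one, with members
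\[\alpha=\sum_{g\in G}a_g\dlog g.\]
Here the $a_g$ and $\iota(\alpha)$ are holomorphic at $z$ and uniformly bounded. Omitting the terms that vanish identically, we have
\[\alpha'=\sum a_g'\dlog g+\sum a_g\frac{g'}g\dlog\frac{g'}g,\qquad d\alpha=\sum a_g\dlog a_g\wedge\dlog g.\]
In case (3), $\alpha'\equiv\sum a_g\,d(g'/g)$ modulo $\bK\,dF$.

Fix an integer $m_0$. Only finitely many functions are differentiated in this proof. We put the non-zero ones in $G_1$, and in case (3) we choose $Y$ so that those lying in $F^+$ are morphisms to $\bP^1$. For such a function $h$, the form $dh$ is regular at $z$ in the corresponding lattice whenever $h$ is holomorphic at $z$.

The three expressions above have norm $\prec1$, and they have poles of order at most $2$ everywhere. The points where $|\mathrm{ord}_z\,g|>m_0$ for some $g\in G$ have reduced counting function at most $CT/m_0$, with $C$ independent of $m_0$. We claim that there are no poles at the other points.

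Put $m_g=\mathrm{ord}_z\,g$. The claim is clear if all the $m_g$ vanish. Otherwise choose $x\in G$ with $m_x\ne0$. Then $w=x/x'$ has a simple zero at $z$. Write $g=w^{m_g}u_g$. Since $\iota(\alpha)$ is holomorphic at $z$, so is $b=w^{-1}\sum a_gm_g$, and
\[\alpha=b\,dw+\sum(a_g/u_g)\,du_g.\]
Thus $\alpha'$ and $d\alpha$ are regular at $z$. In case (3), write $g'/g=m_g/(m_xw)+\kappa_g$, where $\kappa_g\in F^+$ is holomorphic at $z$. Modulo $\bK\,dF$ we have $m_x\dlog w\equiv-\dlog u_x$, and so
\[\alpha'\equiv m_x^{-2}\,b\dlog u_x+\sum a_g\,d\kappa_g.\]
This is regular at $z$, which proves the claim.

Taking $m_0$ large gives (2) and (3). It also shows that the linear surjection $U_\bK\to(U_\bK+U_\bK')/U_\bK$ has defect $<\epsilon$ for the lattice induced by $\Lambda_{G_1}$. Lemma \ref{slopes} then gives (1).
\end{proof}

For $\lambda\le0$, let $\cM_\lambda\subset\Omega$ be the sum of the spaces $U_\bK$, where $U$ runs over the admissible lattices with $\mu_{\min}(U)>\lambda$. These spaces form a directed family.

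\begin{prop}\label{Mlambda}
The space $\cM_\lambda$ is stable under $d/dz$, and $d\cM_\lambda\subset\cM_\lambda\wedge\Omega$. The image in $\Omega/\cM_\lambda$ of an admissible lattice, or of the cotangent bundle of a model, has $\mu_{\max}\le\lambda$. Moreover $\iota(\cM_0)=0$.
\end{prop}
\begin{proof}
Stability follows from Lemma \ref{calculus}(1).

Let $V$ be admissible. Add to it an admissible lattice with $\mu_{\min}>\lambda$ whose span contains $V_\bK\cap\cM_\lambda$. This does not change the image of $V$, and now $V\cap\cM_\lambda$ is zero or has $\mu_{\min}>\lambda$. If the image had a non-zero subspace with $\mu_{\min}>\lambda$, its preimage in $V$ would have the same property, and would therefore lie in $\cM_\lambda$. This is absurd, and Lemma \ref{slopes}(4) gives the bound on $\mu_{\max}$.

If $U$ is admissible with $\mu_{\min}(U)>\lambda$, consider the map $U_\bK\to\bigwedge^2(\Omega/\cM_\lambda)$ induced by $d$. It has arbitrarily small defect for lattices with $\mu_{\max}\le2\lambda\le\lambda$, so it is zero. Likewise $\iota\colon U\to\cO$ is zero if $\mu_{\min}(U)>0$.
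\end{proof}

\section{Structural results on positive forms}

We show in this section that $\cM_0$ is finite-dimensional, and deduce Theorem \ref{D}.

\subsection{A degree inequality}

\begin{prop}\label{degree}
Let $F^-\subset F\subset\bK$ be finitely generated over $\bC$, and suppose that the derivatives of the elements of $F^-$ lie in $F$. Let $t_1,\dots,t_\rho$ be a transcendence basis of $F/F^-$ whose derivatives $t_i^{(j)}$, $j\ge1$, are algebraically independent over $F$. If $Y$ is a model with $\bC(Y)=F$, then the image of $\Omega_Y$ in $\bK\,dF/\bK\,dF^-$ has degree at most $0$.
\end{prop}
\begin{proof}
Put $d=\dim Y$ and $d_0=d-\rho$. Let $x_1,\dots,x_{d_0}$ be a transcendence basis of $F^-$. On a birational model $\tilde Y\to Y$, the ordered basis $dx_1,\dots,dx_{d_0},dt_1,\dots,dt_\rho$ defines a flag of subbundles of the pull-back of $\Omega_Y$. Call the successive quotients $L_1,\dots,L_d$. We must prove that $\sum_{i>d_0}\deg L_i\le0$.

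Fix an ample $\mathbb Q$-divisor $A$ on $\tilde Y$. Fix $\delta>0$ so small that $A/2+\sum\epsilon_iL_i$ is ample whenever all $|\epsilon_i|\le\delta$.

\smallskip
1. \emph{Monomials.} Consider $dk$ variables indexed by $(i,j)$, with $i\le d$ and $1\le j\le k$, the variable $(i,j)$ having weight $j$. Let $R$ be the number of monomials of weight at most $M$. Let $a_i$ be the degree of a monomial in the variables of row $i$. We let $M\to\infty$ first and then take $k$ large.

In the limit, $a_i/M$ is distributed as $(\sum_jZ_{ij}/j)/Z$. Here the $Z_{ij}$ are independent standard exponential variables, and $Z$ is their sum plus one more such variable. By R\'enyi's representation, $\sum_jZ_{ij}/j$ has the law of the maximum of $k$ exponential variables, with distribution function $(1-e^{-x})^k$. Take a sufficiently divisible integer $m\sim M\log k/(dk)$. For large $k$ we obtain:
\begin{itemize}
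\item the proportion of monomials with some $a_i<(1-\delta)m$ is $O(e^{-k^{\delta/2}})$;
\item the proportion with some $a_i>(1+\delta)m$ tends to $0$;
\item the mean of $(a_i/m)^{2d}$ is bounded.
\end{itemize}

\smallskip
2. \emph{Sections.} Let $\cE$ be the pull-back to $\tilde Y$ of the bundle of polynomials of weight at most $M$ on the fibres of the jet space $J_k(Y)\to Y$. Put $\cL=m(A-\sum_iL_i)$. Refine the Green--Griffiths filtration by our flag. This filters $\cE\otimes\cL$, with one line bundle quotient
\[mA+\sum_i(a_i-m)L_i\]
for each monomial.

If all $|a_i-m|\le\delta m$, this line bundle has $h^1=0$ and $h^0\ge cm^d$, by Fujita vanishing and Riemann--Roch. In all cases its $h^0$ and $h^1$ are at most $C(m+\sum a_i)^d$. The function $h^0-h^1$ is superadditive in exact sequences. Step 1 and the Cauchy--Schwarz inequality therefore give
\[h^0(\cE\otimes\cL)\ge\tfrac c2\,Rm^d.\]
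Now intersect a subsheaf of rank at most $\eta R$ with the same filtration. At most $\eta R$ graded pieces are non-zero, so the subsheaf has at most $C\sqrt\eta\,Rm^d$ independent sections. The constants are independent of $k$.

\smallskip
3. \emph{Choice of a section.} Write $x_i'=\phi_i\in F$. Let $\mathfrak D$ be the total derivative on the algebra of jets of $F$. Put
\[e_{ij}=\mathfrak D^{j-1}(\mathfrak Dx_i-\phi_i),\qquad t_{ij}=\mathfrak D^jt_i.\]
The monomials of weight at most $M$ in the $e_{ij}$ and $t_{ij}$ form a basis of the generic fibre of $\cE$. For $g\in F$,
\[\mathfrak Dg=\sum(\phi_i+e_{i1})\frac{\partial g}{\partial x_i}+\sum t_{i1}\frac{\partial g}{\partial t_i}.\]
Each application of $\mathfrak D$ thus increases the poles of the coefficients by at most a fixed divisor $B$. So, in this basis, the coefficients of a section of $\cE\otimes\cL$ are sections of $\cL+MB$. The vanishing of one coefficient imposes at most $CM^d$ linear conditions.

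We require the vanishing of all the coefficients for which some $a_i<(1-\delta)m$. This imposes $o(Rm^d)$ conditions, because $k^de^{-k^{\delta/2}}\to0$. On the other hand, the monomials of total $e$-degree greater than $(1+\delta)d_0m$ span a subsheaf of rank $o(R)$. By step 2, some section $P$ satisfies our conditions and does not lie in that subsheaf.

Write $P=\sum_Ie^IP_I(t)$, and let $\nu$ be the least $|I|$ that occurs. Then $\nu\le(1+\delta)d_0m$. Every $e^I$ that occurs with $|I|=\nu$ therefore has row degrees
\begin{equation}\label{balanced}
|a_i-m|\le2d\delta m\qquad(i\le d_0).
\end{equation}

\smallskip
4. \emph{Evaluation.} Let $J=J_k(Y)\times_Y\tilde Y$, and let $\Gamma\subset J$ be the Zariski closure of the $k$-jet of our curve. The $e_{ij}$ vanish on $\Gamma$. By hypothesis, no non-zero $P_I(t)$ does. So the fibrewise Taylor expansion of $P$ along $\Gamma$ begins in degree $\nu$, with the non-zero regular section
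\[\sum_{|I|=\nu}P_I(t)\,(de)^I\in\HH^0\big(\Gamma,\Sym^\nu\Omega_{J/\tilde Y}\otimes\cL\big).\]

The bundle $\Omega_{J/\tilde Y}$ is filtered by the order of the jets, and then by our flag. The quotients are copies of the $L_i$, and the basis $(de_{ij},dt_{ij})$ is adapted to this filtration at the generic point. Take the leading term of our section for the induced lexicographic filtration of $\Sym^\nu$. It is a non-zero regular section on $\Gamma$ of $\cL+\sum_{i\le d_0}a_iL_i$, where the $a_i$ satisfy \eqref{balanced}.

Locally on $\tilde Y$, this section is a polynomial in the jets of regular functions. Along the curve it is therefore holomorphic, non-zero and of norm $\prec1$. Hence
\[0\le\deg A-\sum_{i>d_0}\deg L_i+O(\delta).\]
Let $\delta\to0$, and then let $A\to0$ along a ray.
\end{proof}

\subsection{An algebraicity result}
Proposition \ref{degree} bounds only a determinant, in which negative slopes could cancel positive ones. The next result removes the negative slopes by passing to a subfield.

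\begin{prop}\label{algebraicity}
If $\lambda<0$, then $\cM_\lambda$ is spanned by exact forms.
\end{prop}
\begin{proof}
Put $\cN=\Omega/\cM_\lambda$. By Proposition \ref{Mlambda}, the derivations of $\bK/\bC$ that annihilate $\cM_\lambda$ form a Lie algebra $\cT$. Its field of constants is $\bK_0=\{g:dg\in\cM_\lambda\}$. We must show that $\Omega_{\bK/\bK_0}\to\cN$ is injective.

Let $Y$ be a model, $F=\bC(Y)$, and let $\cN_F$ be the image of $\bK\,dF$ in $\cN$. Put $\rho=\dim\cN_F$. It suffices to prove that $\bK_0F$ has transcendence degree at most $\rho$ over $\bK_0$.

Let $A$ be a very ample divisor on $Y$. Put $V_m=\HH^0(Y,\cO(mA))\subset F$, and give $E=V_m\otimes_\bC\bK$ the trivial lattice. For $P=\sum g_i\otimes c_i\in E$ and $\xi_1,\dots,\xi_j\in\cT$, put
\[\langle P,\xi_1\cdots\xi_j\rangle=\sum c_i\,\xi_1\cdots\xi_j(g_i).\]
Let $E^j$ be the subspace on which all these pairings of length $<j$ vanish. Put $\gr^j=E^j/E^{j+1}$ and $E^\infty=\bigcap E^j$. On $E^j$, the pairing of length $j$ is symmetric and $\bK$-multilinear in the $\xi_i$, and it vanishes if $\xi_j$ kills $F$. Thus $\gr^j$ embeds in $\Sym^j\cN_F$.

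Let $\xi P=\sum g_i\otimes\xi(c_i)$. If $P\in E^{j+1}$, the Leibniz rule shows that $\xi P\in E^j$ and
\[\langle\xi P,\xi_1\cdots\xi_j\rangle=-\langle P,\xi\xi_1\cdots\xi_j\rangle.\]
So the second fundamental form of $E^{j+1}\subset E$ induces an injection $\gr^{j+1}\to\gr^j\otimes\cN$. On a model $Y'$ where the $E^j$ are subbundles, this map is regular for the image of $\Omega_{Y'}$ in $\cN$. Also $\gr^0$ embeds in $\cO(mA)$. Lemma \ref{slopes} and Proposition \ref{Mlambda} give
\[\mu_{\max}(\gr^j)\le m\deg A+j\lambda.\]

The quotient $E/E^\infty$ of a trivial lattice has non-negative degree. Hence at least half of its rank comes from indices $j\le2m\deg A/|\lambda|$. It follows that $\rk(E/E^\infty)=O(m^\rho)$.

Finally, $E^\infty$ is stable under $\cT$, so its reduced echelon basis has coefficients in $\bK_0$. The members of this basis are linear relations over $\bK_0$ between elements of $V_m$. The $\bK_0$-span of $V_m$ thus has dimension $O(m^\rho)$, as required.
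\end{proof}

\subsection{A finiteness result}

\begin{thm}\label{finite}
The space $\cM_0$ is finite-dimensional over $\bK$.
\end{thm}
\begin{proof}
Suppose not. By Noetherianity, $\cM_0$ is generated over $\bK[d/dz]$ by one admissible lattice $U^+$, with $\mu_{\min}(U^+)>\gamma$ for some $\gamma>0$. Put $\lambda=-\gamma/(2n)$.

By Proposition \ref{algebraicity}, the module $\cM_\lambda$ is generated by finitely many forms $dg_i$. Let $F_l$ be the field generated by the derivatives of the $g_i$ of order at most $l+l_0$. Put $\Omega_l=\bK\,dF_l$, so that $\cM_\lambda=\bigcup\Omega_l$.

Differentiation induces linear surjections $\Omega_l/\Omega_{l-1}\to\Omega_{l+1}/\Omega_l$. For $l_0$ large and all $l\ge0$, they are isomorphisms between spaces of some dimension $\rho\le n$. Proposition \ref{degree} then applies to each extension $F_l\subset F_{l+1}$.

We claim that \emph{every admissible lattice $U$ in $\Omega_l$ has an image of degree at most $0$ in $\Omega_l/\Omega_0$}. Indeed, let $1\le i\le l$, and give $\Omega_i/\Omega_{i-1}$ the lattice induced by $U$. By Lemmas \ref{descent} and \ref{calculus}(3), the isomorphism $\Omega_i/\Omega_{i-1}\to\Omega_{i+1}/\Omega_i$ has arbitrarily small defect when the target carries the image of the cotangent bundle of a suitable model of $F_{i+1}$. That image has degree at most $0$. Summing over $i$ proves the claim.

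Choose an admissible lattice $U^-$ with $\mu_{\min}(U^-)>\lambda$ whose span contains $\Omega_0$. Choose $b$ such that $\Omega_b$ contains $U^+$ and $U^-$. Let $U_j^\pm$ be the span of the derivatives of $U^\pm$ of order at most $j$.

Apply Lemma \ref{calculus}(1) repeatedly, with losses whose sum is small. It provides admissible lattices in $U_j^+$, $U_j^-$ and $\Omega_{b+j}$, with $\mu_{\min}$ greater than $\gamma$, $\lambda$ and $-C$ respectively. Here $C$ does not depend on $j$. Let $U$ be the sum of these three lattices.

Filter $\Omega_{b+j}/\Omega_0$ by the images of $U_j^+$ and $U_j^++U_j^-$. This space has dimension $\rho(b+j)$. We have $\dim U_j^+\ge j$, because $\cM_0$ is infinite-dimensional, and $U_j^-\supset\Omega_j$. So the image of $U$ has degree at least
\[\gamma(j-\dim\Omega_0)+\lambda\rho(b+j)-C\rho b.\]
This is positive for large $j$, which contradicts the claim.
\end{proof}

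\begin{proof}[Proof of Theorem \ref{D}]
Choose a smooth affine variety $Y$, with $\bC(Y)\subset\bK$ and a morphism to $X\setminus D$ compatible with $f$, over which $\cM_0$ is defined and is a subbundle of $\Omega_Y$. By Proposition \ref{Mlambda}, it is the conormal bundle of a foliation $\cG$ to which $f_Y$ is tangent.

Let $V\subset N_f^*$ have $\mu_{\min}(V)>0$. Its image in $\Omega$ consists of logarithmic forms killed by $\iota$, so it is admissible. If it is not zero, it has positive minimal slope. Hence it lies in $\cM_0$.
\end{proof}

\section{A generic smoothness theorem for entire curves}\label{smoothness}

This section is devoted to the following result.

\begin{thm}\label{Sard}
Let $(\cX,\cD)\to S$ be a family of pairs. There is a null set $\Sigma\subset S$ with the following property. Suppose that $s\notin\Sigma$, that $L$ controls the family at $s$, and that $f$ is an entire curve in $(X_s,D_s)$. Then, for any choice of radii as in section \ref{prelim}, every non-zero subspace $V\subset N_f^*$ with $\mu_{\min}(V)>0$ satisfies $\mu(V)\le\deg L$.
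\end{thm}

\subsection{The exceptional set}
The statement is local on $S$. We work over a small closed cube for a system of \'etale coordinates $s_j$. Cover $\cX\setminus\cD$ by finitely many affine open sets $\cU$, each with $n$ regular functions that complete the $s_j$ to \'etale coordinates. For $1\le p<n$, we split these functions in all possible ways as $u=(u_1,\dots,u_p)$ and $y=(y_1,\dots,y_{n-p})$.

Fix such a chart and an integer $e\ge n$. We also write $(u,y)$ for the first $n$ coordinates of $\bC^e$. A \emph{datum} $h$ consists of a point $o\in\bC^e$ and polynomial vector fields $\xi_1,\dots,\xi_p$ on $\bC^e$ of degree at most $e$. The data form a finite-dimensional vector space. For an integer $\ell\ge2$, put
\[D_1=\ell^{5p},\qquad D_2=4D_1^2,\qquad m=D_2\ell^5.\]

\begin{prop}\label{auxiliary}
There is a constant $C$ such that, for almost every $s$, the following holds for all large $\ell$ and every datum $h$. There exist polynomials $P_i\ne0$ and $P_{ij}$ in the variables $(u,y_i)$, of degree at most $D_2$ in each $u_a$ and at most $D_1$ in $y_i$, such that
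\begin{equation}\label{vanishing}
\xi^I(P_i)(o)=0\qquad\text{for }|I|<m,
\end{equation}
and such that, at every point of $\cU_s$ and for all $(\lambda_i)\in\bC^{n-p}$,
\begin{equation}\label{condc}
\Big\|\sum_i\lambda_i\Big(dP_i+\sum_jP_{ij}\,ds_j\Big)\Big\|\le\ell^C\Big(\Big\|\sum_i\lambda_i\,d_{X_s}P_i\Big\|+\sum_i|\lambda_iP_i|\Big).
\end{equation}
Here $\xi^I=\xi_1^{I_1}\cdots\xi_p^{I_p}$, and the norms are those of $\Omega_\cX(\log\cD)$ and $\Omega_{X_s}(\log D_s)$.
\end{prop}
\begin{proof}
The system \eqref{vanishing} has at most $m^p=D_2^pD_1$ equations, and it has more unknowns than that. Its matrix $Z(h)$ has entries that are polynomials in $h$ of degree $\ell^{O(1)}$.

Write the characteristic polynomial of $Z^*Z$ as $x^a\chi(x)$, with $\chi(0)\ne0$. The columns of $\chi(Z^*Z)$ span the kernel of $Z$. For a fixed $a$, these columns are real polynomial functions of $h$. We obtain $\ell^{O(1)}$ families $h\mapsto(P_{i,h})_i$, real polynomial of degree $\ell^{O(1)}$, such that for every $h$ one of the families consists of non-zero solutions.

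Fix one family and one index $j$. We may use continuous semialgebraic metrics. Choose a bounded semialgebraic lift $\theta$ of $\partial/\partial s_j$ to $T_\cX(-\log\cD)$. For a real tangent vector $\dot h$ at $h$, let $\dot P_i$ be the derivative of $P_{i,h}$ in that direction. Let $\Lambda\ge1$. Call $s$ \emph{bad} if there is an $h$ such that, for every $\dot h$, there are $x\in\cU_s$ and $\lambda$ with
\begin{equation}\label{bad}
\Big|\sum\lambda_i(\theta P_i+\dot P_i)\Big|>\Lambda\Big(\Big\|\sum\lambda_i\,d_{X_s}P_i\Big\|+\sum|\lambda_iP_i|\Big)\quad\text{at }x.
\end{equation}
This formula has a fixed number of variables, and its complexity is $\ell^{O(1)}$ independently of $\Lambda$.

Restrict to a line on which only $t=\operatorname{Re}s_j$ varies. On its bad part, choose $h(t)$ semialgebraically. Take $\dot h=dh/dt$, which exists outside a finite set. Then choose $x(t)$ and $\lambda(t)$ semialgebraically so that \eqref{bad} holds. Write $dx/dt=\theta+v$, with $v$ tangent to the fibre. We have
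\[\theta P_i+\dot P_i=\frac d{dt}\big[P_{i,h(t)}(x(t))\big]-d_{X_s}P_i(v).\]

Apply Lemma \ref{algLDL} to the functions $P_{i,h(t)}(x(t))$. Apply it also to the $g(x(t))$, where $g$ runs over finitely many rational functions whose logarithmic differentials locally generate $\Omega_\cX(\log\cD)$. For $\Lambda$ large, outside a set of measure $\ell^{O(1)}/\Lambda$, we get $|dP_i/dt|\le\Lambda|P_i|$ and $\|v\|\le\Lambda$. These inequalities contradict \eqref{bad}. By Fubini's theorem, the bad set has measure at most $\ell^{O(1)}/\Lambda$.

Take for $\Lambda$ a power of $\ell$ so large that the union of the bad sets, over all the families and all $j$, has measure at most $\ell^{-2}$. By the Borel--Cantelli lemma, almost every $s$ avoids this union for all large $\ell$. For such an $s$ and any $h$, let $P_{ij}=\dot P_i$, where $\dot h$ is a direction for which \eqref{bad} never holds. Then \eqref{condc} follows.
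\end{proof}

We let $\Sigma$ be the union of the resulting null sets, over all charts, all splittings and all $e$.

\subsection{Lifting conormal forms}
Let $s\notin\Sigma$, and let $f$ and $V$ be as in Theorem \ref{Sard}. Take $Y$, $\varpi$ and $\cG$ from Theorem \ref{D}. After shrinking $Y$, the map $d\varpi$ has constant rank $p$ on $T_\cG$. We have $p\ge1$ because $f$ is not constant, and $p<n$ because $V\ne0$.

Shrinking again, we may assume that $\varpi(Y)$ lies in one chart $\cU_s$, and that there are vector fields $\xi_a$ tangent to $\cG$ with $\xi_a(u_b)=\delta_{ab}$. Embed $Y$ as a closed subvariety of $\bC^e$, with $(u,y)$ as first coordinates. For $e$ large, the $\xi_a$ extend to polynomial fields of degree at most $e$.

Suppose that $f_Y(z)\in Y$. The leaf through this point projects onto a germ of dimension $p$ at $f(z)$. This germ is a graph
\[\tau\longmapsto(u(z)+\tau,\varphi_z(\tau)),\]
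where $u(z)=u(f(z))$. A polynomial $P(u,y)$ restricts on it to $\sum_I\xi^I(P)(f_Y(z))\,\tau^I/I!$. The conormal space of the germ contains the fibre of $V$, and has the basis
\[\beta_i=dy_i-\sum_a\xi_a(y_i)\,du_a.\]

Fix $z_0$ with $f_Y(z_0)\in Y$. Let $r$ be a large radius of our sequence, and rescale the variable so that the circle of radius $r$ becomes the unit circle. The point $z_0$ then tends to $0$. By \eqref{LDL} and Nevanlinna's factorization, there is a holomorphic function $g$ on $\{|z|<1+2/T\}$ such that $g$ and the coordinates of $gf_Y$ are holomorphic and bounded by $1$, and $|g(z_0)|\ge e^{-CT}$. Put
\[E_\ell=\{z:|z|<1+1/T,\ |g(z)|>e^{-\ell}\}.\]

\begin{prop}\label{lifting}
For $r$ large and every integer $\ell\ge T^2$, the inclusion $V\to f^*\Omega_{X_s}(\log D_s)$ lifts over $E_\ell$ to a holomorphic map $V\to f^*\Omega_\cX(\log\cD)$ of norm at most $\ell^C$. The constant $C$ does not depend on $r$ or $\ell$.
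\end{prop}
\begin{proof}
Let $E'$ be the $e^{-3\ell}$-neighbourhood of $E_\ell$. On $E'$ we have $|z|<1+3/(2T)$ and $|g|>e^{-2\ell}$, hence $|f_Y|=O(e^{2\ell})$. Regular functions on $Y$ have polynomial growth. So, for $z\in E'$:
\begin{itemize}
\item the chart $(u,y)$ and the graph $\varphi_z$ are defined, and bounded by $e^{O(\ell)}$, on polydiscs of radius $e^{-O(\ell)}$;
\item the matrices of our metrics in the frame $(du,dy,ds)$, their inverses and their first derivatives are $e^{O(\ell)}$ there, and so is $f_Y'$.
\end{itemize}
Thus a displacement of size $e^{-c\ell^2}$ changes all norms by a factor $1+o(1)$.

Apply Proposition \ref{auxiliary} to the datum $(f_Y(z_0),\xi)$. Rescale each $P_i$, together with the $P_{ij}$, so that its largest coefficient is $1$. Using \eqref{condc} on a fixed ball, we see that the coefficients of the $P_{ij}$ are at most $\exp(\ell^{O(1)})$.

\smallskip
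1. \emph{The $P_i$ are small on the graphs.} The polynomial $\xi^I(P_i)/I!$ has degree $O(D_2+|I|)$, and the sum of the moduli of its coefficients is at most $C^{D_2+|I|}$. The curve $f_Y$ is tangent to $\cG$. So, by \eqref{vanishing}, this polynomial vanishes along $f_Y$ to order at least $m-|I|$ at $z_0$.

Let $|I|\le m/2$. Multiply by a power of $g$ and apply the Schwarz lemma. On $E'$ we get
\[|\xi^I(P_i)(f_Y)/I!|\le\exp\big(O(\ell(D_2+|I|))-cm/T\big).\]
For $|I|>m/2$ the same bound holds without the last term. Let $\tau$ lie on the torus $|\tau_a|=e^{-\ell^2}$. Summing the Taylor series and using $T\le\ell^{1/2}$, we find
\begin{equation}\label{small}
|P_i(u(z)+\tau,\varphi_z(\tau))|\le\exp(-D_2\ell^4)\qquad(z\in E').
\end{equation}

\smallskip
2. \emph{A random displacement.} The hypersurface $P_i=0$ may be very singular near the curve, so we evaluate $dP_i$ slightly away from it. Let $\tilde\varphi_z$ be the Taylor polynomial of $\varphi_z$ of order $D_1\ell^4$. Put $\eta=\exp(-D_1\ell^4)$ and
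\[G_i(z;\tau,w)=P_i\big(u(z)+\tau,\ \tilde\varphi_{z,i}(\tau)+w\big).\]
Choose $(\tau,w)$ uniformly on the torus $|\tau_a|=e^{-\ell^2}$, $|w|=\eta$. We claim that, for each $z\in E'$, with probability $1-O(e^{-\ell^3})$,
\begin{equation}\label{dominant}
|\partial_wG_i|\ge\exp(-\ell^{O(1)}),\qquad|G_i|+|\partial_\tau G_i|\le e^{-\ell^4}|\partial_wG_i|.
\end{equation}
Each of the three estimates below holds with that probability.

First, by the Remez inequality, the polynomial $P_i(u(z)+\tau,\cdot)$ has a coefficient of size at least $\exp(-O(D_2\ell^3))$. This remains true after recentring it at $\varphi_{z,i}(\tau)$. By \eqref{small}, it then has a root within $D_1\exp(-D_2\ell^4/(2D_1))=D_1\eta^2$ of that centre. Also $|\varphi_z(\tau)-\tilde\varphi_z(\tau)|\le\eta^2$. So $G_i(z;\tau,\cdot)$ has a root in $|w|<\eta$, and
\[\exp(-\ell^{O(1)})\le\max_{|w|=\eta}|G_i|\le2\eta\max_{|w|=\eta}|\partial_wG_i|.\]

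Second, the Remez inequality in $w$ gives $|\partial_wG_i|\ge e^{-O(D_1\ell^3)}\max|\partial_wG_i|$.

Third, $G_i$ has degree $\ell^{O(1)}$ in each $\tau_a$. Keeping $\tau_a$ away from its roots gives $|\partial_\tau G_i|\le e^{2\ell^3}|G_i|$. Together these estimates prove \eqref{dominant}.

By Fubini's theorem we can now fix $(\tau,w)$ so that \eqref{dominant} holds for all $i$ and all $z\in E'$ outside a set of area $O(e^{-\ell^3})$. Call these points $z$ \emph{good}.

\smallskip
3. \emph{A meromorphic lift.} Let $x(z)\in\cU_s$ be the point near $f(z)$ with coordinates $u(z)+\tau$ and $\tilde\varphi_{z,i}(\tau)+w$. Put
\[b_{ij}(z)=P_{ij}(x(z))/\partial_wG_i(z;\tau,w).\]
The $b_{ij}$ are rational functions of $f_Y$, so they are meromorphic. For a matrix $b$, let $\nu_z(b)$ be the operator norm at $f(z)$ of the lift
\[\beta_i\longmapsto dy_i-\sum_a\xi_a(y_i)\,du_a+\sum_jb_{ij}\,ds_j.\]
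At a good point, \eqref{dominant} shows that the coefficients of $dP_i/\partial_wG_i$ at $x(z)$ differ from those of $\beta_i$ by $O(e^{-\ell^2/2})$. It also shows that $|P_i/\partial_wG_i|\le e^{-\ell^4}$ there. Apply \eqref{condc} at $x(z)$, with $\lambda_i/\partial_wG_i$ in place of $\lambda_i$. This gives $\nu_z(b(z))\le2\ell^C$ at good points.

\smallskip
4. \emph{Removing the poles.} Multiply the numerator and denominator of $b_{ij}$ by a power of $g$. They become holomorphic on $|z|<1+2/T$ and bounded by $\exp(\ell^{O(1)})$. At a good point near $z_0$, the denominator is at least $\exp(-\ell^{O(1)})$.

Put $\delta=e^{-\ell^2}$. By the Poisson--Jensen formula, $b$ has $\ell^{O(1)}$ poles in $|z|<1+7/(4T)$. Moreover $\log|b|\le\ell^{O(1)}$ at the points of $E'$ at distance at least $\delta/2$ from the poles.

Let $E''$ be the $e^{-4\ell}$-neighbourhood of $E_\ell$. Let $z$ be within $e^{-4\ell}$ of $E''$, and at distance at least $\delta$ from the poles. On the disc $|\zeta-z|<\delta/2$, the function $\log\nu_z(b(\zeta))$ is subharmonic and at most $\ell^{O(1)}$. It is at most $\log(3\ell^C)$ outside a set of area $O(e^{-\ell^3})$. Hence $\nu_z(b(z))\le4\ell^C$, and in particular $|b(z)|\le e^{O(\ell)}$.

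Consider the components of the $\delta$-neighbourhood of the poles that meet $E''$. Their boundaries have total length at most $\ell^{O(1)}\delta$, and the preceding bound holds on them. Let $b^0$ be obtained from $b$ by subtracting its principal parts in these components. It is holomorphic on $E''$.

By Cauchy's formula, $|b-b^0|\le e^{O(\ell)}\sqrt\delta$ at distance at least $\sqrt\delta$ from the poles. So $\nu_z(b^0(z))\le5\ell^C$ at such points of $E''$. The components of the $\sqrt\delta$-neighbourhood of the poles have diameter at most $\ell^{O(1)}\sqrt\delta$. The maximum principle on these components gives $\nu_z(b^0(z))\le6\ell^C$ everywhere on $E_\ell$. The lift defined by $b^0$, restricted to $V$, has the required properties.
\end{proof}

\subsection{End of the proof of Theorem \ref{Sard}}
The curve may carry a large part of its area outside any given $E_\ell$. We therefore combine the lifts at all scales.

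Put $q=\rk V$, and let $A$ be an ample divisor on $X_s$. Let $\epsilon>0$. Since $L$ controls the family, there are an integer $k\ge1$ and a line bundle $B$ on $X_s$ such that $\deg B\le k(q\deg L+\epsilon\deg A)$ and
\[\Sym^k\Big(\bigwedge\nolimits^qT_\cX(-\log\cD)_{|X_s}\Big)\otimes B\]
is generated by global sections $\sigma_i$. Put $M=(\det V^*)^{\otimes k}\otimes f^*B$.

The transpose of the lift of Proposition \ref{lifting} sends the $\sigma_i$ to holomorphic sections $\sigma_{i,\ell}$ of $M$ on $E_\ell$. Put $v_\ell=\frac12\log\sum_i\|\sigma_{i,\ell}\|^2$. Then
\[dd^cv_\ell+c_1(M)\ge0,\qquad-C_0\le v_\ell\le C_0\log\ell,\]
with $dd^c=\frac i\pi\partial\bar\partial$ and $C_0$ independent of $r$ and $\ell$. The lower bound holds because the $\sigma_i$ generate, and the transpose extends the projection $f^*T_{X_s}(-\log D_s)\to V^*$.

Put $\ell_j=4^j\lceil T^2\rceil$ for $j\ge0$. On $E_{\ell_j}$, define
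\[w_j=v_{\ell_j}+\ell_j^{-1/2}\log|g|-2C_0\log\ell_j.\]
Then $w_j\le-C_0\log\ell_j$ and $w_0(z_0)\ge-O(\log T)$. Near the points where $|g|=e^{-\ell_j}$, we have
\[w_{j+1}-w_j\ge\tfrac13\sqrt{\ell_j}-O(\log\ell_j)>0.\]
Let $w(z)$ be the largest of the $w_j(z)$ that are defined at $z$. Away from the zeros of $g$, it is locally a maximum of finitely many of the $w_j$, so $dd^cw+c_1(M)\ge0$ there. Since $w\le0$, this inequality extends across the zeros of $g$ to the whole disc $|z|<1+1/T$.

Apply Jensen's formula on the unit disc, with centre $z_0$. It shows that the characteristic function of $M$ with this centre is at least $w(z_0)\ge-O(\log T)$. Since $z_0\to0$, moving the centre to $0$ changes the characteristic function by $o(T)$. Hence $\deg M\ge0$, which gives $\deg V\le q\deg L+\epsilon\deg A$. Letting $\epsilon\to0$ completes the proof. \qed

\section{Proofs of Theorems \ref{A}, \ref{B} and \ref{C}}

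\subsection{Proof of Theorem \ref{A}}
Take $\Sigma$ from Theorem \ref{Sard}. Suppose that the inequality fails for some $s\notin\Sigma$. Then there are $\epsilon>0$ and a sequence of regular radii tending to infinity along which
\[T(r,f,K_{X_s}+D_s)-N^{(1)}(r,f,D_s)\ge(n-1)\,T(r,f,L)+\epsilon\,T(r).\]
Use this sequence to define degrees. By \eqref{conormal}, $\deg N_f^*>(n-1)\deg L$. In particular $n>1$. By Lemma \ref{slopes}(4), some non-zero subspace $V\subset N_f^*$ satisfies $\mu_{\min}(V)>\deg L\ge0$. This contradicts Theorem \ref{Sard}. \qed

\subsection{Proofs of Theorems \ref{B} and \ref{C}}
Let $L_i$ be line bundles on $X$, with surjections $W_i\otimes\cO_X\to L_i$ from finite-dimensional vector spaces $W_i$. Let $M_i$ be their kernels. Let $S\subset\prod W_i$ be the dense open set of tuples that define smooth divisors with normal crossings, and let $\cD\subset\cX=X\times S$ be the universal divisor.

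A local vector field $\xi$ on $X$ lifts to a field tangent to $\cD$: it suffices to vary each equation $F_i$ by a local section of $W_i\otimes\cO_X$ that maps to $-\xi(F_i)$. The logarithmic fields along $S$ are the variations whose values are divisible by $F_i$. Hence there is an exact sequence
\[0\to\bigoplus_i(M_i\oplus\cO_X)\to T_\cX(-\log\cD)_{|X_s}\to T_X\to0.\]
A nef divisor $L$ therefore controls the family as soon as $T_X\langle L\rangle$ and all the $M_i\langle L\rangle$ are nef.

For Theorem \ref{B}, let $W_i$ be the space of homogeneous forms of the prescribed degree. The bundle $M_i\otimes\cO(H)$ is globally generated, because the syzygies of a power of the irrelevant ideal are generated by linear ones. So $tH$ controls the family, and Theorem \ref{A} applies. For $X=\bP^n$ one may take $t=1$, which gives \eqref{Cartan}.

For Theorem \ref{C}, take $W_1=\HH^0(A,m\Theta)$. The basepoint-freeness threshold of $m\Theta$ is at most $1/m$. By \cite[\S8]{JP}, the twisted bundle $M_1\langle x\Theta\rangle$ then satisfies the index theorem with index $0$ for every rational $x>m/(m-1)$. Pulling back by a multiplication map and applying \cite{Deb}, we see that it is ample. Thus $\frac m{m-1}\Theta$ controls the family. Theorem \ref{A} gives
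\[T(r,f,D)\le N^{(1)}(r,f,D)+\tfrac{n-1}{m-1}\,T(r,f,D)+o(T(r))\;||,\]
which is the stated estimate. \qed

\subsection{Optimality}
Let $D=H_1+\dots+H_q$ be a union of $q>2n$ hyperplanes in general position. Consider the line through the two points $H_1\cap\dots\cap H_n$ and $H_{n+1}\cap\dots\cap H_{2n}$. It is not contained in $D$, and it meets $D$ in at most $q-2n$ further points. Let $f$ be the exponential map onto the complement of the two points in this line. Then
\[N^{(1)}(r,f,D)\le(q-2n)\,T(r,f,H)+O(1).\]
So the coefficient in \eqref{Cartan} cannot be increased for any such arrangement.

\end{document}
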